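\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\newtheorem{Th}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Cor}{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Real-analytic metrics on the sphere whose geodesic flows admit integrals
rational in momenta, and polynomial integrals of prescribed least degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct real-analytic Riemannian metrics on the two-sphere whose geodesic flows
have a nontrivial integral rational in momenta but no nontrivial polynomial integral,
and we find all rational integrals of these metrics. The degrees $m,n\ge1$ of the
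numerator and the denominator can be prescribed whenever $mn$ is even; for integrals
without singularities this condition is also necessary. This is a global counterpart of
Kozlov's local existence theorem. As an application, for every $k\ge3$ we obtain
real-analytic metrics on the sphere for which the least degree of a nontrivial
polynomial integral is exactly $k$.
\end{abstract}

\section{Introduction}

\subsection{Definitions and the statement of the problem}\label{defs}

Let $g$ be a real-analytic Riemannian metric on a connected surface $M$, let
$H=\frac12\sum g^{ij}p_ip_j$ be its Hamiltonian, and let $U=\{2H=1\}\subset T^*M$.
By a {\it polynomial of degree $m$} we mean a function on $T^*M$ that is a homogeneous
polynomial of degree $m$ in the momenta, with real-analytic coefficients. A
{\it rational integral of bidegree $(m,n)$} is a quotient $F=P/Q$ of polynomials of
degrees $m$ and $n$ such that $Q\not\equiv0$ and $\{H,F\}=0$. Being homogeneous, it is
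determined by its degree of homogeneity and its restriction to $U$. We call $F$
\begin{itemize}
\item {\it trivial}, if it is constant on $U$;
\item {\it irreducible}, if on an open dense set of cotangent planes $P$ and $Q$ are
coprime and neither is divisible by $H$;
\item {\it nonsingular}, if $P$ and $Q$ have no common zero on $U$.
\end{itemize}
For polynomial integrals, analyticity of the coefficients is no restriction: the equation
$\{H,P\}=0$ is a linear system with analytic coefficients and injective symbol, so its
smooth solutions are analytic.

A quotient of two polynomial integrals is of course a rational integral. The
interesting rational integrals are those that do not arise in this way. They were
considered already by Darboux \cite{Darboux}. Kozlov \cite{Kozlov14} proved, by means of
the Cauchy--Kovalevskaya theorem, that rational integrals with prescribed degrees of the
numerator and the denominator exist locally. Explicit local examples were found by
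Agapov and Shubin \cite{AS}, the fractional-linear case was studied by Agafonov and Alves
\cite{AA}, and Kruglikov \cite{Kr} related rational integrals to relative Killing tensors.
We know of no earlier example on a closed surface. The subject of this paper is the
global question.

\medskip
{\bf Problem.} {\it Is there a metric on a closed surface whose geodesic flow has a
nontrivial rational integral, although all its polynomial integrals are trivial? If so,
which bidegrees occur?}
\medskip

We answer the first question affirmatively. We answer the second one completely for
nonsingular integrals on the sphere.

The following notation is used throughout. Suppose $M$ is oriented, and let
$r_\theta:U\to U$ be the rotation of the fibres by the angle $\theta$. For a function
$\varphi$ on $U$ and $R\in U$ put
$$
\varphi(R,\zeta):=\varphi(r_\theta R),\qquad \zeta=e^{i\theta}.
$$
We keep the same symbol for the meromorphic extension in $\zeta$, when there is one. The
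exponents occurring in the Fourier series of the functions $\varphi(R,\cdot)$ are the
{\it modes} of $\varphi$. Polynomials of degree $m$ correspond to real analytic functions
on $U$ with modes in $\{-m,-m+2,\dots,m\}$. The coefficients of $\zeta^{-m}$ and $\zeta^m$
are complex conjugate. Up to nonzero factors they are the values of the polynomial on the
two complex isotropic directions, so they vanish exactly where it is divisible by $H$.

\subsection{Metrics on the sphere whose geodesic flows admit rational integrals}

\begin{Th}\label{main}
Let $m,n\ge1$.
\begin{itemize}
\item[(a)] Suppose $mn$ is even. Then there are real-analytic metrics on $S^2$,
arbitrarily $C^\infty$-close to the round one, whose geodesic flow has a nonsingular
irreducible rational integral $F$ of bidegree $(m,n)$ and no nontrivial polynomial
integral. Every rational integral of such a metric is, on $U$, a rational function
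of $F$.
\item[(b)] Suppose $mn$ is odd. Then no metric on $S^2$ has a nonsingular rational
integral of bidegree $(m,n)$.
\end{itemize}
\end{Th}

\begin{Rem}
A nontrivial nonsingular integral gives the nonconstant analytic integral
$P^2/(P^2+Q^2)$ on $U$. By Kozlov's theorem \cite{Kozlov79}, this is impossible on closed
surfaces of negative Euler characteristic. We do not decide the Problem separately for the
torus, the Klein bottle and the projective plane, nor for integrals with singularities
when $mn$ is odd. All geodesics of our metrics are closed.
\end{Rem}

Our argument is related to the method by which Matveev \cite{Mat12} classified the quadratic
integrals on closed Lorentzian surfaces, and which in the Riemannian case goes back to
Birkhoff and Kolokoltsov \cite{Kol}. One evaluates the integral on the isotropic
directions. The result depends on only one of the two isotropic coordinates and defines
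an invariant object, the Birkhoff--Kolokoltsov form, which is strongly restricted if the
surface is closed. The isotropic directions enter our proof in two ways. First, we keep the whole Laurent
expansion of an integral at the isotropic direction, and not only its leading term. This
turns each rational integral into a meromorphic function near a compact complex curve,
and so lets us list all of them. Second, a real function whose
expansion has a pole of finite order is automatically polynomial in momenta, so
integrals can be produced by prescribing their poles.

\subsection{A family of metrics whose rational integrals can all be found}

{\bf Model Example.} Let $z\cdot z'$ be the standard complex bilinear product on $\C^3$.
Consider the quadric $\cS=\{z\cdot z=1\}$, with real locus $S^2$, and the holomorphic
symplectic form
$$
\Omega_z(a,b)=\det(z,a,b),\qquad a,b\in T_z\cS .
$$
Take a nonconstant real-analytic function $f:S^2\to[-1,1]$ that is odd, $f(-z)=-f(z)$, and
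algebraic over the field of rational functions on $\cS$. Put
\begin{equation}\label{h}
K=h\circ f,\qquad h(c)=\sum_{j\ge0}(c/2)^{3^j}.
\end{equation}
By Hadamard's gap theorem, the circle $|c|=2$ is the natural boundary of $h$.

The function $K$ is odd and extends holomorphically to a neighbourhood of $S^2$ in $\cS$.
Let $\Phi_\tau$ be the flow of the vector field $X_K$ given by $\iota_{X_K}\Omega=dK$. It
is defined near $S^2$ for small {\it complex} $\tau$, and preserves $\Omega$ and $f$. It
commutes with $z\mapsto-z$, because both $\Omega$ and $K$ are odd. For small real $\eps$
we obtain the surface
$$
\Sigma_\eps=\Phi_{i\eps}(S^2)\subset\cS .
$$
It will be the space of oriented geodesics of our metric.

\medskip
We regard $SO(3)$ as the set of positive orthonormal frames $R=(e_1,e_2,e_3)$, fibred over
$S^2$ by $R\mapsto e_3$, with the circle action
$$
r_\theta R=(e_1\cos\theta+e_2\sin\theta,\ -e_1\sin\theta+e_2\cos\theta,\ e_3).
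$$
We denote by $C\subset\CP^2$ the conic $z\cdot z=0$.

\begin{Th}\label{metric}
For all sufficiently small $|\eps|$ there are a Riemannian metric $g_\eps$ on $S^2$, an
identification of its unit cotangent bundle $U$ with $SO(3)$ respecting the projections
and the rotations, and a submersion $w:U\to S^2$, with the following properties. These
objects are real-analytic, jointly with the parameter $\eps$. For $\eps=0$ the metric is
round and $w=e_1$. Moreover:
\begin{itemize}
\item[(a)] The map $Z=\Phi_{i\eps}\circ w:U\to\Sigma_\eps$ is constant along the geodesic
flow. All geodesics are closed.
\item[(b)] All modes of $Z$ are odd and $\ge-1$. The coefficient $v(R)\in\C^3$ of
$\zeta^{-1}$ in $Z(R,\zeta)$ is nonzero, and $R\mapsto[v(R)]$ induces a diffeomorphism
$S^2\to C$.
\end{itemize}
\end{Th}

Theorem \ref{metric} is a local real-analytic form of the correspondence of LeBrun and
Mason \cite{LM1,LM2} between Zoll metrics and holomorphic discs with boundary on a totally
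real surface, and the construction is theirs. The existence of Zoll deformations of the
round metric is due to Guillemin \cite{Gui}. We include a direct proof because we need
property (b) in this form. What is new here is the choice \eqref{h} and the next theorem.

\begin{Th}\label{integrals}
Let $g_\eps$ be as in Theorem \ref{metric}.
\begin{itemize}
\item[(a)] Let $A,B$ be real homogeneous polynomials on $\R^3$ of degrees $m,n$ such that
$B>0$ and $d(A/B)\wedge df=0$ on $S^2$. For small $|\eps|$, the function $(A/B)\circ Z$ is
the restriction to $U$ of a rational integral $P/Q$ of bidegree $(m,n)$, with $Q>0$ on
$U$. More precisely,
$$
P=u\cdot(A\circ Z),\qquad Q=u\cdot(B\circ Z),
$$
where $u(R,\zeta)$ is holomorphic and nowhere zero in $|\zeta|<1$, depends continuously on
$\eps$, and equals $1$ for $\eps=0$.
\item[(b)] For all sufficiently small $\eps\ne0$, every rational integral of $g_\eps$ equals
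$\widehat G\circ Z$ on $U$, where $\widehat G$ is a rational function on $\cS$ that is real
on $S^2$ and satisfies $d\widehat G\wedge df=0$.
\end{itemize}
\end{Th}

\section{Applications}

\subsection{Application I: rational integrals of prescribed bidegree, and the proof of
Theorem \ref{main}}

Let $m\ge1$, let $n\ge0$ be even, and assume $(m,n)\ne(2,0)$. Put $\nu=1$ if $m$ is odd and
$\nu=2$ if $m$ is even. Define
\begin{equation}\label{AB}
A=z_3^{\nu}\bigl((z\cdot z)^{(m-\nu)/2}+z_2^{m-\nu}\bigr),\qquad
B=2(z\cdot z)^{n/2}+z_2^n,\qquad
f=z_3\left(\frac{1+z_2^{m-\nu}}{2+z_2^n}\right)^{1/\nu}.
\end{equation}
The function $f$ is as required in the Model Example, and $A/B=f^\nu$ on $S^2$.

\begin{Lemma}\label{explicit}
For the data \eqref{AB} and small $\eps\ne0$, let $F=P/Q$ be the integral given by
Theorem \ref{integrals}(a). Then:
\begin{itemize}
\item[(i)] $F$ is irreducible;
\item[(ii)] every rational integral equals $\gamma(F)$ on $U$ for some $\gamma\in\R(t)$;
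\item[(iii)] if $\gamma$ is nonconstant and $\gamma(F)$ is the restriction to $U$ of a
polynomial, then $n=0$ and $\gamma$ is a polynomial.
\end{itemize}
\end{Lemma}

{\bf Proof.} (i) The coefficients of $\zeta^{-m}$ in $P$ and of $\zeta^{-n}$ in $Q$ are
\begin{equation}\label{lead}
u(R,0)A(v(R))\qquad\text{and}\qquad u(R,0)B(v(R)).
\end{equation}
On the cone $z\cdot z=0$, the polynomials $A$ and $B$ are nonzero multiples of
$z_3^\nu z_2^{m-\nu}$ and $z_2^n$. By Theorem \ref{metric}(b), both coefficients are
nonzero for generic $R$.

The polynomials $1+t^{m-\nu}$ and $2+t^n$ have only simple roots and no common root. In
particular $A$ and $B$ are coprime, and so are their restrictions to a generic real plane.
For $\eps=0$, the polynomials $P$ and $Q$ are these restrictions. Hence the resultant of
$\zeta^mP$ and $\zeta^nQ$ is nonzero at some $R$ for $\eps=0$, and therefore for small
$\eps$. Being analytic in $R$, it is nonzero on an open dense set.

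(ii) We claim that the generic level curve of $A/B$ on $\cS$ is irreducible. It is the
double cover $z_1^2=1-z_2^2-z_3^2$ of the plane curve
$$
\Gamma_c:\qquad z_3^\nu=c\,\frac{2+z_2^n}{1+z_2^{m-\nu}} .
$$
For $c\ne0$ the curve $\Gamma_c$ is irreducible. This is clear for $\nu=1$. For $\nu=2$ the
right-hand side has a simple zero or a simple pole, because $(m,n)\ne(2,0)$, and so is not
a square. Next, $A/B$ is nonconstant on the conic $z_1=0$, $z_2^2+z_3^2=1$. Thus for generic
$c$ the curve $\Gamma_c$ meets this conic transversally at some point. There
$1-z_2^2-z_3^2$ has a simple zero on $\Gamma_c$, and the claim follows.

The function $\widehat G$ from Theorem \ref{integrals}(b) is locally constant on the level
curves. By the claim it is constant on the generic one, so $\widehat G=\gamma(A/B)$ with
$\gamma$ rational. Since $\widehat G$ and $A/B$ are real on $S^2$, the function $\gamma$ is
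real.

(iii) Let $c\in\C\cup\{\infty\}$ be a pole of $\gamma$, and let $R$ be generic. The function
$\gamma(F(R,\zeta))$ is a Laurent polynomial in $\zeta$. Therefore $F(R,\zeta)\ne c$ for all
$\zeta\in\C\setminus\{0\}$.

Suppose $c$ is finite. Put $d=m$ if $c=0$, and $d=\max(m,n)$ otherwise. Then the
coefficients of $\zeta^{-d}$ and of $\zeta^{d}$ in $P-cQ$ are both nonzero. If $c=0$ or
$m\ne n$, this follows directly from \eqref{lead}. If $m=n$, it follows from \eqref{lead}
because $A/B$ is a nonconstant function on $C$. Hence $P-cQ$ has a zero in
$\C\setminus\{0\}$. By (i) we have $Q\ne0$ there, so $F=c$, a contradiction.

Thus $\gamma$ is a polynomial, and $c=\infty$. If $n>0$, then $Q$ has a zero in
$\C\setminus\{0\}$, at which $F=\infty$. Hence $n=0$. Lemma \ref{explicit} is proved.

\medskip
{\bf Proof of Theorem \ref{main}.} (a) Replacing $F$ by $1/F$ exchanges $m$ and $n$, so we
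may assume that $n\ge2$ is even. The assertion then follows from Lemma \ref{explicit}; the
integral is nonsingular because $Q>0$.

(b) If $P$ and $Q$ have odd degrees and no common zero, then $(P,Q):U\to\R^2\setminus\{0\}$
is an odd map on each fibre. Its winding number along a fibre is therefore odd. But the
fibre has finite order in $\pi_1(U)=\mathbb Z/2$, so this winding number is zero.
Theorem \ref{main} is proved.

\subsection{Application II: real-analytic metrics with prescribed least degree of a
polynomial integral}

The classical integrable metrics on the sphere have integrals of degree at most four. It
was conjectured that a polynomial integral on the sphere can always be replaced by a
nontrivial one of degree at most four; see \cite{BKF}, and \cite{BMMT} for a discussion.
Kiyohara \cite{Kio} constructed $C^\infty$ Zoll metrics with integrals of arbitrarily high
degree, and Matveev \cite{Mat25} proved that the degree in these examples cannot be
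lowered. These metrics have constant curvature on an open set and are not analytic. Analytic
Zoll metrics with a cubic integral are studied in \cite{DMPS}, but they are rotationally
symmetric and so have a linear integral. The case $n=0$ of our construction gives the
following.

\begin{Cor}\label{poly}
For every $k\ge3$ there are real-analytic metrics on $S^2$, arbitrarily $C^\infty$-close to
the round one, with an integral $F$ of degree $k$ that is not divisible by $H$ and such
that every polynomial integral is a polynomial in $H$ and $F$. In particular, all
polynomial integrals of degree less than $k$ are trivial.
\end{Cor}

{\bf Proof.} Apply Lemma \ref{explicit} with $(m,n)=(k,0)$. Then $Q$ is a positive function
on $S^2$, so $F$ is a polynomial. A polynomial integral $G$ of degree $d$ equals
$\sum_{j\le l}\gamma_jF^j$ on $U$, with $\gamma_l\ne0$. The mode $-lk$ occurs on the right,
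so $d\ge lk$. By parity, only the terms with $jk\equiv d\pmod 2$ are present. Therefore
$G=\sum\gamma_jF^j(2H)^{(d-jk)/2}$. Corollary \ref{poly} is proved.

\section{Local theory: Birkhoff--Kolokoltsov forms to all orders}\label{local}

In this section $g$ is any real-analytic metric on an oriented surface. Let $X$ be the
geodesic vector field on $U$ and $V$ the generator of $r_\theta$. The fields $V,X,[V,X]$ form
a frame, and $[V,[V,X]]=-X$. Hence
$$
X=X_-+X_+,\qquad [V,X_\pm]=\pm iX_\pm ,
$$
where $V,X_-,X_+$ are pointwise linearly independent over $\C$. Let $D$ be the open unit
disc, and let $\partial_\theta$ be its rotation field.

\begin{Lemma}\label{BK}
Let $\varphi_1,\varphi_2$ be complex-valued real-analytic functions on $U$ whose modes are
bounded below. Suppose $\varphi_2X\varphi_1=\varphi_1X\varphi_2$. Then the function
$\varphi=\varphi_1(R,\zeta)/\varphi_2(R,\zeta)$ on $U\times(D\setminus\{0\})$ is annihilated,
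wherever its denominator is nonzero, by the vector fields
\begin{equation}\label{three}
\frac{\partial}{\partial\bar\zeta},\qquad V-\partial_\theta,\qquad X_-+\zeta^2X_+ .
\end{equation}
\end{Lemma}

{\bf Proof.} The functions $\varphi_j(R,\zeta)$ are holomorphic in $\zeta$ on the punctured
disc, with a pole of bounded order at $0$, and smooth up to $|\zeta|=1$. This accounts for
the first field. The identity $\varphi_j(r_\theta R,e^{-i\theta}\zeta)=\varphi_j(R,\zeta)$
holds for $|\zeta|=1$, hence inside, and accounts for the second.

Since $r_\theta^*X_\pm=e^{\pm i\theta}X_\pm$, for $|\zeta|=1$ we have
$$
(X\varphi_j)(R,\zeta)=(\zeta^{-1}X_-+\zeta X_+)\,\varphi_j(R,\zeta),
$$
the derivatives on the right being taken in $R$. Put $L=X_-+\zeta^2X_+$. The function
$\varphi_2L\varphi_1-\varphi_1L\varphi_2$ is meromorphic in $\zeta$ and vanishes on the unit
circle, so it vanishes identically. Lemma \ref{BK} is proved.

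\begin{Rem}
The leading Laurent coefficient of $\varphi$ is annihilated by $X_-$. In isothermal
coordinates this is the Cauchy--Riemann equation, so the leading coefficient is a
holomorphic differential. This is the Birkhoff--Kolokoltsov form of \cite{Kol}; its real
analogue is used in \cite{Mat12}. The fields \eqref{three} define a complex structure on
the disc bundle $(U\times D)/S^1$. Such structures appear in \cite{LM1} and, under the name
of transport twistor space, in \cite{BP}.
\end{Rem}

\begin{Lemma}\label{mero}
Let $p$ and $q\not\equiv0$ be complex-valued real-analytic functions near a point of $\C^2$.
If $p/q$ is holomorphic where $q\ne0$, then near this point it coincides there with a
meromorphic function.
\end{Lemma}

{\bf Proof.} Write $p=p(s,\bar s)$ and $q=q(s,\bar s)$, where $p(s,t)$ and $q(s,t)$ are
holomorphic on a polydisc in $\C^2\times\C^2$. The identities
$q\,\partial_{t_j}p=p\,\partial_{t_j}q$ hold for $t=\bar s$, hence everywhere. Thus $p/q$ does
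not depend on $t$. It equals $p(s,t_0)/q(s,t_0)$ for any $t_0$ with
$q(\cdot,t_0)\not\equiv0$. Lemma \ref{mero} is proved.

\section{Construction of the metrics and the proof of Theorem \ref{metric}}

\subsection{Notation, conventions, and the plan of the proof}

In this section $U=SO(3)$, and $V$ is the generator of $r_\theta$. We write $H^1$ for the
Sobolev space of functions on the circle $|\zeta|=1$, and $\Pi$ for the projection onto the
negative modes. The space $H^1$ is a Banach algebra embedded in $C^0$, and substitution of
$H^1$-loops into a holomorphic map is a holomorphic operation.

In \S\ref{discs} we deform the great circles of $S^2$ to loops on $\Sigma_\eps$ that extend
to the disc with a simple pole. This gives the map $Z$. In \S\ref{form} we show that
$Z^*\Omega$ has only the modes $\pm1$, and read off the metric.

\subsection{The great circles deform to discs with boundary on $\Sigma_\eps$}\label{discs}

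Let $\mathcal E$ be the space of pairs $(a,b)$ of real $H^1$-functions such that $a$ has only
nonzero even modes, and $b$ has only odd modes different from $\pm1$. Let $\mathcal E'$ be the
space of pairs of complex $H^1$-functions having only negative even modes.

For $R\in U$ put $t(\theta)=e_1\cos\theta+e_2\sin\theta$. For small $(a,b)\in\mathcal E$ consider
the loops
$$
\ell=\sqrt{1-a^2-b^2}\;t+a\,t'+b\,e_3\quad\text{in }S^2,\qquad
z=\Phi_{i\eps}\circ\ell\quad\text{in }\Sigma_\eps .
$$
Both are odd functions of $\zeta$. Put $z_\pm=z\cdot(e_1\pm ie_2)$ and $z_\perp=z\cdot e_3$, so
that $z_+z_-+z_\perp^2=1$. We want to solve the equation
\begin{equation}\label{RH}
\bigl(\Pi(\zeta z_-),\ \Pi(\zeta z_\perp)\bigr)=0 .
\end{equation}
Its left-hand side is a real-analytic function of $(\eps,R,a,b)$ with values in $\mathcal E'$.

For $\eps=0$ we have $\zeta z_-=\sqrt{1-a^2-b^2}-ia$ and $\zeta z_\perp=\zeta b$. Thus
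$(a,b)=0$ is a solution, and the differential at this solution is
$$
(a,b)\mapsto\bigl(-i\,\Pi a,\ \Pi(\zeta b)\bigr).
$$
A real function is determined by its nonpositive modes, so this is an isomorphism
$\mathcal E\to\mathcal E'$ of real Banach spaces. By the analytic implicit function theorem and
the compactness of $U$, for small $|\eps|$ equation \eqref{RH} has a unique small solution,
and it is analytic in $(\eps,R)$. Denote the corresponding loops by $\ell_R$ and $z_R$.

Replacing $R$ by $r_\phi R$ and shifting $\theta$ by $\phi$ in $a$ and $b$ preserves
\eqref{RH}. By uniqueness, $z_{r_\phi R}(\zeta)=z_R(e^{i\phi}\zeta)$. Put $w(R)=\ell_R(1)$ and
$Z(R)=z_R(1)$. These maps are analytic in $(\eps,R)$, and $Z(R,\zeta)=z_R(\zeta)$. For $\eps=0$
we have $w=e_1$, so $w$ is a submersion for small $|\eps|$.

By \eqref{RH}, the functions $\zeta z_-$ and $\zeta z_\perp$ extend holomorphically to $D$. The
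first is uniformly close to $1$, so it has no zeros. Therefore
$$
\zeta z_+=\frac{\zeta^2-(\zeta z_\perp)^2}{\zeta z_-}
$$
is holomorphic as well. Thus $z_R$ extends to an odd holomorphic map
$D\setminus\{0\}\to\cS$ with a simple pole at $0$. Its residue $v(R)$ is nonzero and satisfies
$v\cdot v=0$. The point $[v(R)]\in C$ depends only on $e_3$. For $\eps=0$ it is $[e_1+ie_2]$,
which gives a diffeomorphism $S^2\to C$. The same is then true for small $|\eps|$. This proves
part (b).

\subsection{The form $Z^*\Omega$ determines a Riemannian metric}\label{form}

The form $\omega=Z^*\Omega=w^*\Omega$ on $U$ is real and closed.

\begin{Lemma}\label{omega}
$\mathcal L_V^2\omega=-\omega$.
\end{Lemma}

{\bf Proof.} Fix $\xi_1,\xi_2\in T_RU$, and let $\delta_jz$ be the derivative of $z_R(\zeta)$ in
the direction $\xi_j$. For $\zeta=e^{i\theta}$ we have
$$
(r_\theta^*\omega)(\xi_1,\xi_2)=\lambda(\zeta):=\det(z,\delta_1z,\delta_2z).
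$$
The function $\lambda$ is odd, holomorphic in the punctured disc, and real on the circle.
The vectors $\delta_jz$ are orthogonal to $z$, and $z\cdot z=1$. Hence
$$
\delta_1z\times\delta_2z=\lambda\,z .
$$
The left-hand side has a pole of order at most two, and $z$ has a pole of order exactly
one. So the pole of $\lambda$ is at most simple. Being odd and real on the circle, $\lambda$
is a linear combination of $\cos\theta$ and $\sin\theta$ there. Lemma \ref{omega} is proved.

\medskip
Put $\alpha=-\iota_V\mathcal L_V\omega$ and $\beta=\iota_V\omega$. By Lemma \ref{omega} and Cartan's
formula,
\begin{equation}\label{structure}
\alpha(V)=\beta(V)=0,\qquad \mathcal L_V\alpha=\beta,\qquad \mathcal L_V\beta=-\alpha,\qquad
d\alpha=\omega .
\end{equation}
Therefore $\alpha^2+\beta^2$ is the pull-back of an analytic symmetric tensor $g_\eps$ on $S^2$.
For $\eps=0$ we find $\beta=e_3\cdot de_1=-e_1\cdot de_3$ and $\alpha=e_2\cdot de_3$, so $g_0$ is the
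round metric. Hence $g_\eps$ is a Riemannian metric for small $|\eps|$.

Regard $\alpha_R$ and $\beta_R$ as covectors on $S^2$ at the point $e_3$. They form a
$g_\eps$-orthonormal basis, and \eqref{structure} gives
$\alpha_{r_\theta R}=\alpha_R\cos\theta+\beta_R\sin\theta$. Thus $R\mapsto\alpha_R$ identifies $U$
with the unit cotangent bundle of $g_\eps$. It takes $r_\theta$ to the rotation, for a suitable
orientation of $S^2$, and $\alpha$ to the Liouville form.

The geodesic vector field spans the kernel of $d\alpha=w^*\Omega$, which is the kernel of $dw$.
So the trajectories of the geodesic flow are the connected components of the fibres of $w$.
They are compact, and $Z$ is constant on them. Theorem \ref{metric} is proved.

\section{Global theory and the proof of Theorem \ref{integrals}}

We prove part (a) in \S\ref{parta}. Part (b) takes two steps. In \S\ref{rat} we show that
every rational integral comes from a rational function on $\cS$ that is real on $\Sigma_\eps$.
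In \S\ref{trans} we show that such a function is functionally dependent on $f$. Only the
second step uses the special choice of $h$.

\subsection{Rational functions preserved by the flow $\Phi$ give rational integrals}
\label{parta}

Since $d(A/B)\wedge df=0$, the flow $\Phi_\tau$ preserves $A/B$. Hence
$(A/B)\circ Z=(A/B)\circ w$. This function is real, and it is constant along the geodesic flow.

The degree $n$ is even, since $B>0$ on $S^2$. For small $|\eps|$ the real part of $B\circ Z$ is
positive, so $\log(B\circ Z)$ is an analytic function on $U$ with only even modes. Write
$$
\log B(Z(R,\zeta))=\sum_k c_k\zeta^k,\qquad\text{and put}\qquad
\log u(R,\zeta)=-i\,\mathrm{Im}\,c_0+\sum_{k>0}(\bar c_{-k}-c_k)\zeta^k .
$$
The second series is obtained from the first by a bounded real-linear operator on $H^1$ that
commutes with rotations. Thus $u$ is a real-analytic function on $U$, analytic also in $\eps$.
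Its modes are even and nonnegative, it has no zeros in the disc, and $u=1$ for $\eps=0$.

By construction, $\log u+\log(B\circ Z)$ is real on $U$. Hence $Q=u\cdot(B\circ Z)$ is positive,
and $P=u\cdot(A\circ Z)=Q\cdot(A/B)\circ Z$ is real. By Theorem \ref{metric}(b), the modes of $P$
are $\ge-m$ and have the parity of $m$. As $P$ is real, they are also $\le m$. So $P$ is the
restriction of a polynomial of degree $m$. In the same way $Q$ is the restriction of a
polynomial of degree $n$. Their quotient is homogeneous and constant along the flow on $U$,
so it is an integral. Part (a) is proved.

\subsection{Every rational integral comes from a rational function on $\cS$}\label{rat}

We use the following classical theorem (see Barth \cite{Barth}): {\it a meromorphic function
on a connected neighbourhood of a connected algebraic curve in $\CP^2$ is the restriction of a
rational function.}

\begin{Prop}\label{P1}
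Every rational integral $G$ of $g_\eps$ equals $\widehat G\circ Z$ on $U$, for a rational
function $\widehat G$ on $\cS$.
\end{Prop}

{\bf Proof.} Let $\overline\cS=\{[z_0:z]\in\CP^3\mid z\cdot z=z_0^2\}$. We identify its curve at
infinity $z_0=0$ with $C$. Consider the real-analytic map
$$
\Psi:U\times D\to\overline\cS,\qquad \Psi(R,\zeta)=[\zeta:\zeta Z(R,\zeta)].
$$
It descends to the disc bundle $W=(U\times D)/S^1$, where the circle acts by
$(R,\zeta)\mapsto(r_\theta R,e^{-i\theta}\zeta)$. By Theorem \ref{metric}(b), it maps the zero
section diffeomorphically onto $C$. If $v_j(R)\ne0$, then $z_0/z_j$ is a local defining function
of $C$, and its pull-back is $\zeta/(v_j(R)+O(\zeta^2))$. Thus the differential of the map
$W\to\overline\cS$ is invertible along the zero section. For small $\delta$, the part
$|\zeta|<\delta$ of $W$ is therefore mapped by a real-analytic diffeomorphism onto a connected
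neighbourhood $\mathcal N$ of $C$.

The components of $Z$ satisfy the hypothesis of Lemma \ref{BK}, with $\varphi_2=1$. So the
fields \eqref{three} annihilate the pull-backs of local holomorphic functions on $\mathcal N$; at
$\zeta=0$ this follows by continuity. The three fields are pointwise independent. On the other
hand, $\Psi$ is a submersion from a five-dimensional manifold to a complex surface, so the
complex tangent vectors annihilating these pull-backs form a space of dimension three. This
space is therefore spanned by \eqref{three}, and $d\Psi$ maps it onto $T^{0,1}\mathcal N$.

Now let $G=P/Q$. The function $P(R,\zeta)/Q(R,\zeta)$ is invariant under the circle action, so
we may regard it as a function on $\mathcal N$. Locally it is a quotient of real-analytic
functions. By Lemma \ref{BK} and the previous paragraph, it is holomorphic where the
denominator is nonzero. By Lemma \ref{mero}, it is meromorphic on $\mathcal N$.

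Since $Z$ is odd in $\zeta$, the set $\mathcal N$ is invariant under the involution
$z_0\mapsto-z_0$. The quotient of $\overline\cS$ by this involution is $\CP^2$. The even part of
our function, and the product of its odd part with $z_0/z_1$, descend to meromorphic functions
on a connected neighbourhood of $C$ in $\CP^2$. Both are rational by the theorem quoted above.
Hence our function is a quotient $\widehat A/\widehat B$ of polynomials on $\cS$.

The identity
$$
P(R,\zeta)\,\widehat B(Z(R,\zeta))=Q(R,\zeta)\,\widehat A(Z(R,\zeta))
$$
holds for $0<|\zeta|<\delta$, and so for $0<|\zeta|\le1$. Finally $\widehat B\circ Z\not\equiv0$,
because a holomorphic function vanishing on $\Sigma_\eps=\Phi_{i\eps}(S^2)$ vanishes near it. So
we can take $\widehat G=\widehat A/\widehat B$. Proposition \ref{P1} is proved.

\subsection{A rational function that is real on $\Sigma_\eps$ depends on $f$}\label{trans}

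We first record a standard property of abelian integrals.

\begin{Lemma}\label{abel}
Let $D_0$ and $D_1\subset D_2$ be discs in $\C$. Let $\rho:D_0\times D_2\to\C$ and
$Y:D_0\times D_1\to D_2$ be holomorphic algebraic functions, with $\partial_yY\ne0$. Suppose that
$$
I(c)=\int_y^{Y(c,y)}\rho(c,s)\,ds
$$
does not depend on $y$. Then there is a finite set $E\subset\C$ such that $I$ continues
analytically along every path in $\C\setminus E$ starting in $D_0$.
\end{Lemma}

{\bf Proof.} There is a nonzero squarefree polynomial $\Delta(c,s)$ such that $\rho$ continues
analytically along all paths in $\{\Delta\ne0\}$. Since $\partial_yY\ne0$, we can fix $y_0\in D_1$
such that $Y_0(c)=Y(c,y_0)$ is an algebraic function and neither $\Delta(c,y_0)$ nor
$\Delta(c,Y_0(c))$ vanishes identically.

Outside a finite set $E$ of values of $c$, the roots of $\Delta(c,\cdot)$ and all branches of $Y_0$
are finite and holomorphic in $c$, the roots are pairwise distinct, and they differ from $y_0$
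and from the branches of $Y_0$. For $c\in D_0\setminus E$, choose the path of integration in $D_2$
from $y_0$ to $Y_0(c)$ so that it avoids the roots. When $c$ moves in $\C\setminus E$, this path can
be deformed continuously, with endpoints $y_0$ and $Y_0(c)$, so that it still avoids the roots.
The integral of the continued function $\rho$ along the deformed path is holomorphic in $c$, and
continues $I$. Lemma \ref{abel} is proved.

\begin{Prop}\label{P2}
For all sufficiently small $\eps\ne0$, every rational function $\widehat G$ on $\cS$ that is real
on $\Sigma_\eps$ satisfies $d\widehat G\wedge df=0$.
\end{Prop}

{\bf Proof.} We first fix the size of $\eps$, independently of $\widehat G$. Take a point of $S^2$
at which $df\ne0$. Let $y$ be one of the functions $z_1,z_2,z_3$, chosen so that $c=f$ and $y$ are
holomorphic coordinates on $\cS$ near this point. In a small coordinate bidisc $D_0\times D_2$ we
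have $\Omega=\rho(c,y)\,dy\wedge dc$, where $\rho$ is algebraic and nowhere zero. Then
$$
X_K=\frac{h'(c)}{\rho(c,y)}\,\frac{\partial}{\partial y}.
$$
Let $D_1$ be a smaller concentric disc in $D_2$. For small $|\eps|$, the map $\Phi_{2i\eps}$ has the
form $(c,y)\mapsto(c,Y(c,y))$ on $D_0\times D_1$, where $Y$ takes values in $D_2$,
$\partial_yY\ne0$, and
\begin{equation}\label{time}
\int_y^{Y(c,y)}\rho(c,s)\,ds=2i\eps\,h'(c).
\end{equation}
We take the bidisc and $|\eps|$ so small that all compositions below are defined on a fixed
connected neighbourhood of $S^2$ containing the bidisc.

Let $\widehat G^*$ be the rational function obtained from $\widehat G$ by conjugating the
coefficients. For $z\in S^2$, the point conjugate to $\Phi_{i\eps}(z)$ is $\Phi_{-i\eps}(z)$. So the
reality of $\widehat G$ on $\Sigma_\eps$ means that
$\widehat G\circ\Phi_{i\eps}=\widehat G^*\circ\Phi_{-i\eps}$ on $S^2$. By the identity theorem this
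holds in a neighbourhood of $S^2$. Composing with $\Phi_{i\eps}$, we obtain
\begin{equation}\label{reflect}
\widehat G\circ\Phi_{2i\eps}=\widehat G^* .
\end{equation}

Suppose $d\widehat G\wedge df\not\equiv0$. Then $f$ and $\widehat G$ are algebraically independent
algebraic functions on the surface $\cS$, so $y$ is algebraic over $\C(f,\widehat G)$. Compose this
algebraic relation with $\Phi_{2i\eps}$. By \eqref{reflect} and $f\circ\Phi_{2i\eps}=f$, the function
$Y$ is algebraic over $\C(f,\widehat G^*)$. Thus $Y$ is an algebraic function of $(c,y)$.

By \eqref{time} and Lemma \ref{abel}, the function $h'$ continues analytically along all paths
avoiding a finite set $E$. Choose such a path that runs inside the disc $|c|<2$ and ends at a
point of the circle $|c|=2$ not belonging to $E$. Then $h$ extends holomorphically across this
point. This is impossible, since the circle is the natural boundary of $h$.
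Proposition \ref{P2} is proved.

\subsection{Final step of the proof of Theorem \ref{integrals}}

Let $G$ be a rational integral of $g_\eps$, where $\eps\ne0$ is small. By Proposition \ref{P1}, we
have $G=\widehat G\circ Z$ on $U$. The function $G$ is real and $Z$ maps $U$ onto $\Sigma_\eps$, so
$\widehat G$ is real on $\Sigma_\eps$ wherever it is defined. By Proposition \ref{P2},
$d\widehat G\wedge df=0$. Consequently $\widehat G\circ\Phi_{i\eps}=\widehat G$, and $\widehat G$ is real
on $S^2$ as well. This gives part (b). Theorem \ref{integrals} is proved.

\end{document}
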